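\documentclass[12pt]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\p}{\mathfrak p}\newcommand{\f}{\mathfrak f}\newcommand{\q}{\mathfrak q}
\newcommand{\kk}{\mathfrak k}\newcommand{\pa}{\mathfrak a}\newcommand{\pb}{\mathfrak b}
\newcommand{\tc}{{}^0\mathfrak t}
\newcommand{\C}{\mathbb C}\newcommand{\R}{\mathbb R}\newcommand{\Q}{\mathbb Q}\newcommand{\Z}{\mathbb Z}
\DeclareMathOperator{\lin}{lin}\DeclareMathOperator{\New}{New}\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ord}{ord}\DeclareMathOperator{\ini}{in}\DeclareMathOperator{\tp}{top}
\DeclareMathOperator{\Ver}{Vert}\DeclareMathOperator{\re}{Re}

\title{Irreducibility of exponential integrals over polytopes\\ and of exponential sums}
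\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\p$ be a convex polytope and $I(\p;\alpha)=\int_\p e^{\langle\alpha,x\rangle}dx$. We find all factorizations of $I(\p;\cdot)$ into entire functions. If $\p$ has dimension at least two and is not a Cartesian product, then the zero divisor of $I(\p;\cdot)$ is reduced and irreducible. Neither rationality nor general position is assumed. This answers a question of Bianchi for all polytopes.

We also treat arbitrary finite exponential sums with real frequencies. If such a sum is irreducible in the ring of exponential sums, and its frequencies are not collinear, then its zero set has exactly one irreducible component that is not a hyperplane.

As applications, uniform measures on polytopes have unique factorization under convolution, and we list all compactly supported distributions whose Fourier transform has the same modulus as that of a given polytope.
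\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Irreducibility: continuous setting}
Fix an $n$-dimensional Euclidean space $V$ and a convex polytope $\p\subset V$ with non-empty interior. Brion's formula \cite{brion} expresses its Fourier--Laplace transform, an entire function of $\alpha\in V_\C$, as a finite sum:
\begin{equation}\label{brion}
I(\p;\alpha):=\int_\p e^{\langle\alpha,x\rangle}dx=\sum_{v\in\Ver(\p)}R_v(\alpha)\,e^{\langle\alpha,v\rangle}.
\end{equation}
Here $R_v$ is a rational function that depends only on the tangent cone at $v$. The individual terms have poles where $\alpha$ is constant on a face of positive dimension. Peterson \cite{peterson} regroups the sum at such points into contributions of faces, and obtains polytopal versions of Laplace's method and of stationary phase. Those results describe the size of $I(\p;\cdot)$. We use degenerations of the same kind to describe its zeros.

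We write $\p=\p_1\oplus\p_2$ if $\p=\p_1+\p_2$, with summands of positive dimension parallel to complementary subspaces. In that case $I(\p;\cdot)$ is a constant times the product of the transforms of the summands. If there is no such decomposition, $\p$ is \emph{indecomposable}. Products are not the only convex bodies whose transform factors: the transform of a segment vanishes on infinitely many hyperplanes, and that of a ball on infinitely many quadrics. Bianchi \cite[Problem 3]{bianchi16} asked for geometric conditions on a convex body which guarantee that its transform cannot be factored. He also pointed out that, for general bodies, the question is tied to the Pompeiu problem. For polytopes we give a complete answer.

\begin{theorem}[proof in Section \ref{sec_cont}]\label{thm_main}
Let $\p$ be an indecomposable convex polytope of dimension $n\ge2$. Then the zero divisor of $I(\p;\cdot)$ is reduced and irreducible. Equivalently, if $I(\p;\cdot)=FG$ with $F$ and $G$ entire, then exactly one of $F$, $G$ has zeros.
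\end{theorem}

Every polytope is a direct sum of indecomposable ones. Its zero divisor therefore consists of one irreducible hypersurface for each summand of dimension at least two, and of the hyperplanes $\langle\alpha,e\rangle=2\pi im$, $m\in\Z\setminus\{0\}$, for each summand that is a segment with edge vector $e$.

The first step is algebraic. Let $K$ be the field of rational functions of $\alpha$, and let $K[V]$ be the group algebra of $V$, with basis $X^a$, $a\in V$. We regard \eqref{brion} as the element $I(\p)=\sum_vR_vX^v$ of $K[V]$.

\begin{theorem}[proof in Section \ref{sec_alg}]\label{thm_alg}
Under the hypotheses of Theorem \ref{thm_main}, $I(\p)$ is irreducible in $K[V]$, and also in $\overline K[V]$, where $\overline K$ is an algebraic closure of $K$.
\end{theorem}

\subsection{Irreducibility: discrete setting}
An \emph{exponential sum} is a finite sum $f(\alpha)=\sum_ac_ae^{\langle\alpha,a\rangle}$ with $a\in V$ and $c_a\in\C$. These sums form the ring $\C[V]$. Sums over the lattice points of a polytope are examples, but we allow arbitrary real frequencies $a$, which may generate a dense subgroup of $V$.

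Ritt \cite{ritt27} showed that an exponential sum is a product of finitely many irreducible sums and of polynomials in a single exponential. He also showed that an entire quotient of two exponential sums is an exponential sum \cite{ritt29}; see \cite{BD} for several variables. These theorems say nothing about \emph{arbitrary} entire factors. In one variable nothing can be said, since any subset of the zeros defines one. In several variables the situation is rigid.

\begin{theorem}[proof in Section \ref{sec_disc}]\label{thm_sums}
Let $f$ be irreducible in $\C[V]$, and suppose that its frequencies do not lie on a line. Then exactly one irreducible component of $\{f=0\}$ is not a hyperplane, and $f$ vanishes to order one along it.
\end{theorem}

So every entire factor of an exponential sum has, up to hyperplanes, the divisor of an exponential sum. We have not found this statement in the literature. Hyperplanes do occur: the irreducible sum $(e^{\alpha_1}-1)+e^{\alpha_2}(e^{\sqrt2\alpha_1}-1)$ vanishes on $\alpha_1=0$. Whether they are always finite in number is the subject of Shapiro's conjecture on common zeros of exponential sums, which we do not address.

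The two settings are linked by letting $\alpha$ tend to infinity in an imaginary direction $i\omega$. There $I(\p;\cdot)$ is modelled on an exponential sum with coefficients $R_v(\omega)$. Theorem \ref{thm_alg} makes the model irreducible for almost every $\omega$, and Theorem \ref{thm_sums} then applies to it.

\subsection{A detailed example}\label{sec_example}
Let $\pa=[-1,1]^2$, let $\pb$ be the square with vertices $(\pm1,0)$, $(0,\pm1)$, and let $\p=\pa+\pb$, an octagon. Let $F$ be the transform of arc length on $\partial\pa$, and $G$ that of arc length on $\partial\pb$ divided by $\sqrt2$. The coefficient of $F$ at $(1,1)$ and the coefficient of $G$ at $(0,1)$ multiply to
\[
\Big(\frac1{\alpha_1}+\frac1{\alpha_2}\Big)\Big(\frac1{\alpha_2-\alpha_1}+\frac1{\alpha_2+\alpha_1}\Big)=\frac2{\alpha_1(\alpha_2-\alpha_1)}=2R_{(1,2)}.
\]
By symmetry the same happens at all eight vertices. The remaining products fall on the vertices of $\pb$, and adding them gives
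\[
FG=2I(\p)+2I(\pb).
\]
Thus the function $1_\p+1_\pb$, which agrees with $1_\p$ near the boundary, has a reducible transform. Theorem \ref{thm_main} cannot be read off from a neighbourhood of $\partial\p$. This octagon is the shape of the last case in the proof of Theorem \ref{thm_alg}; see Section \ref{sec_plane}.

\subsection{Applications and earlier work}
For a polytope $\q\subset V$ of any dimension, let $\mu_\q$ be the uniform probability measure on $\q$.

\begin{corollary}[Unique factorization]\label{cor_ufd}
Let $\p_1,\dots,\p_r\subset V$ be indecomposable polytopes of positive dimension.
\begin{enumerate}
\item If $\dim\p_1\ge2$ and $\mu_{\p_1}$ is the convolution of two compactly supported distributions, then one of them is a multiple of a Dirac mass.
\item The convolution $\mu_{\p_1}*\dots*\mu_{\p_r}$ determines $r$, and determines the $\p_i$ up to translation and order.
\end{enumerate}
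\end{corollary}

Bianchi \cite{bianchi_cross} proved that $1_\p*1_\q$ determines two polygons, with exceptions built from parallelograms. By part (2), in every dimension the only ambiguity, apart from translations, is a regrouping of direct summands.

\begin{corollary}[Phase retrieval]\label{cor_phase}
Let $\p=\p_1\oplus\dots\oplus\p_r$ with each $\p_i$ indecomposable. A compactly supported distribution $\mu$ on $V$ satisfies $|\widehat\mu|=|\widehat{1_\p}|$ on $V$ if and only if $\mu=c\,1_\q$, where $|c|=1$ and $\q$ is a translate of $\pm\p_1\oplus\dots\oplus\pm\p_r$.
\end{corollary}

The link between phase retrieval and irreducibility is classical \cite{BN,SH}. When $\mu$ is assumed to be the indicator function of a convex body, this is Matheron's covariogram problem. Uniqueness up to translation and reflection is known there for polygons \cite{nagel}, planar convex bodies \cite{AB}, and simplicial polytopes in general position \cite{GSW}. In $\R^3$ it was proved for polytopes in \cite{bianchi09} and recently for all convex bodies in \cite{LLSY}. Bianchi also found the examples obtained by reflecting one summand; see \cite{bianchi09}. In Corollary \ref{cor_phase} the dimension is arbitrary, and the competitor need not be convex, positive, or even a function.

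Several ideas below come from elsewhere. The use of Newton polytopes to study factorizations goes back to Ostrowski, and the construction of Minkowski summands from weights on edges to Shephard \cite{shephard}. Lemma \ref{lem_ax} is a standard kind of consequence of Ax's theorem; compare \cite{BY}. In Section \ref{sec_two} we sum test functions over zeros and show that the resulting distribution has discrete spectrum, as in the work of Kurasov--Sarnak \cite{KS} and Olevskii--Ulanovskii \cite{OU} on Fourier quasicrystals. The new point there is that in two variables this can be done for a single component of the zero set.

\section{Background and notation}

\subsection{Polytopes and cones}
We identify $V$ with its dual and view $x\in V$ as the linear form $x(\alpha)=\langle\alpha,x\rangle$ on $V_\C$. Its kernel is $x^\perp$. For $\omega\in V$, the face of $\p$ on which $\omega$ is maximal is $\p^\omega$. The linear space parallel to a face $\f$ is $\lin(\f)$. As in \cite{peterson}, $\tc_\f^\p$ is the transverse cone of $\f$, moved to the origin. It is the tangent cone at the vertex $\pi\f$ of $\pi\p$, where $\pi$ is the projection onto $\lin(\f)^\perp$. A \emph{prism with axis $u$} is a segment parallel to $u$, or a direct sum of such a segment and another polytope.

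For a pointed full-dimensional cone $\kk$ with apex $0$, the integral $\int_\kk e^{x(\alpha)}dx$ extends to a non-zero rational function $R(\kk)$, homogeneous of degree $-n$. If $\kk$ is generated by a basis $w_1,\dots,w_n$, then
\begin{equation}\label{simplicial}
R(\kk)=|\det(w_1,\dots,w_n)|\prod_j(-w_j(\alpha))^{-1}.
\end{equation}
We set $R(\kk)=0$ if $\kk$ contains a line or has empty interior. Then $R$ respects all linear relations that hold almost everywhere between indicator functions of cones \cite{barvinok}. Triangulating without new rays shows that $R_v=R(\tc_v^\p)$ has at most simple poles, and only along hyperplanes $e^\perp$ with $e$ an edge direction. Since $I(\p;t\alpha)$ is regular at $t=0$, we have
\begin{equation}\label{sumzero}
\sum_vR_v=0.
\end{equation}

\subsection{Group algebras}
Let $k$ be a field of characteristic zero. Finitely many elements of $k[V]$ always lie in $k[\Gamma]$ for a finitely generated subgroup $\Gamma\subset V$, and $k[\Gamma]$ is a ring of Laurent polynomials. So $k[V]$ is a domain, and its units are the monomials. The \emph{Newton polytope} $\New(F)$ of $F=\sum F_aX^a$ is the convex hull of its support, and $\New(FG)=\New(F)+\New(G)$. The part $\tp_\omega F$ of $F$ supported on $\New(F)^\omega$ is multiplicative in $F$. A \emph{column} of $F$ in the direction $u$ is the part of $F$ supported on one line parallel to $u$.

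Irreducibility is preserved by twisting $X^a\mapsto\chi(a)X^a$ with a character $\chi:V\to k^*$. It is also preserved by a linear map $V\to V'$ that is injective on the $\Q$-span $U$ of the support. To see this, write $V'=U\oplus U'$ over $\Q$ and grade $k[V']$ by $U'$; factors of a homogeneous element are homogeneous.

\begin{lemma}\label{lem_indep}
Let $Y\subset V_\C$ be an irreducible algebraic variety, and let $a_1,\dots,a_r\in V$ have no difference constant on $Y$. Then the functions $e^{a_j(\alpha)}$ are linearly independent over $\C(Y)$.
\end{lemma}
\begin{proof}
Take a shortest relation $\sum r_je^{a_j}=0$, and divide so that $r_1=1$ and $a_1=0$. Differentiating gives a shorter relation, so $dr_2/r_2=-da_2$. On a smooth compactification of $Y$ the left side has at most simple poles, while the right side has a pole of higher order.
\end{proof}

Hence $X^a\mapsto e^{a(\alpha)}$ embeds $K[V]$ in the meromorphic functions. We use two more consequences.
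\begin{itemize}
\item[(E)] Suppose the coefficients of $F\in K[V]$ have at most simple poles along $e^\perp$. Then the function $F$ has no pole along $e^\perp$ if and only if, in each column in the direction $e$, the sum of the coefficients has no pole along $e^\perp$.
\item[(H)] If a non-zero exponential sum vanishes on a hyperplane, then the hyperplane is $\{u(\alpha)=c\}$ for a difference $u$ of two frequencies, and every column in the direction $u$ vanishes on it.
\end{itemize}

\subsection{Exponential sums in one variable}\label{sec_onevar}
Let $p(t)\neq0$ be an exponential sum in one variable. Its zeros lie in a vertical strip. The number of zeros in a horizontal strip of height one is bounded in terms of the frequencies alone \cite[Part III, Problem 206]{PS}. In any vertical strip, $|p|$ is bounded below at points whose distance from the zeros is at least a given $\eta>0$ \cite[Chapter VI]{levin}.

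\section{Degenerations of Brion's formula}

\subsection{Leading terms along a subspace}
Let $W\subset V$ be a subspace of dimension $m$, and let $\pi$ be the projection onto $W^\perp$. Write $\alpha=\beta+\gamma$ with $\beta\in W_\C$ and $\gamma\in W^\perp_\C$. For $F\in K[V]\setminus\{0\}$, expand the coefficients in powers of $\varepsilon$:
\[
\sum_aF_a(\varepsilon\beta+\gamma)X^a=\varepsilon^{-\rho_W(F)}\big(\ini_WF+O(\varepsilon)\big),\qquad \ini_WF\in K[V]\setminus\{0\}.
\]
Then $\rho_W$ is additive on products and $\ini_W$ is multiplicative. The next lemma gives the top-order terms of the degenerate Brion formula of \cite{peterson}, in the form we need.

\begin{lemma}\label{lem_degen}
If $W$ is the direction space of a face of $\p$, then $\rho_W(I(\p))=m$ and
\[
\ini_WI(\p)=\sum_{\lin(\f)=W}R(\tc_\f^\p)(\gamma)\sum_{v\in\Ver(\f)}R(\tc_v^\f)(\beta)\,X^v .
\]
\end{lemma}
\begin{proof}
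Let $\kk=\tc_v^\p$. Cut $\kk$ by the orthants of a basis adapted to $W$, and triangulate the pieces. For each resulting simplicial cone $\sigma$, the set $\sigma\cap W$ is a face of $\sigma$. By \eqref{simplicial}, $\varepsilon^mR(\sigma)(\varepsilon\beta+\gamma)$ tends to $R((\sigma\cap W)\times\pi\sigma)$, which is zero unless $\dim(\sigma\cap W)=m$.

For almost all $(x,y)\in W\times W^\perp$, the point $x+\delta y$ lies in $\sigma$ for all small $\delta>0$ exactly when $(x,y)\in(\sigma\cap W)\times\pi\sigma$. The same holds for $\kk$. So these products tile $(\kk\cap W)\times\pi\kk$, and
\[
\varepsilon^mR(\kk)(\varepsilon\beta+\gamma)\longrightarrow R(\kk\cap W)(\beta)\,R(\pi\kk)(\gamma).
\]
The limit is non-zero exactly when $\kk\cap W$ has dimension $m$ and $\pi\kk$ is pointed, that is, when $\kk\cap W$ is an $m$-dimensional face of $\kk$.
\end{proof}

In particular, $R_v$ does have a pole along $e^\perp$ for each edge $e$ at $v$.

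\subsection{Recognizing prisms}
Fix a unit vector $u$, and let $\pi$ be the projection onto $u^\perp$. Write $\p=\{x+yu: x\in\pi\p,\ y_-(x)\le y\le y_+(x)\}$. The chord length $y_+-y_-$ is concave. Call an edge parallel to $u$ \emph{flat} if the chord length is constant near the image of that edge in $\pi\p$.

\begin{lemma}\label{lem_flat}
\begin{enumerate}
\item An edge $[v,w]$ for which $R_v/R_w$ is constant is flat.
\item If the fibre over every vertex of $\pi\p$ is a flat edge, then $\p$ is a prism with axis $u$.
\end{enumerate}
In particular, if the vertices of $\p$ fall into pairs $\{v,w\}$ with $w-v$ parallel to $u$ and $R_v/R_w$ constant, then $\p$ is a prism.
\end{lemma}
\begin{proof}
(1) Let $w$ lie above $v$, and let $\kk$ be the transverse cone of the edge. The tangent cones at $v$ and $w$ are $\{y\ge\phi_-(x)\}$ and $\{y\le\phi_+(x)\}$, with $x\in\kk$. For $\gamma$ in the interior of the polar of $\kk$ and small $s\neq0$,
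\[
R_v(\gamma+su)=-\frac1s\int_\kk e^{x(\gamma)+s\phi_-(x)}dx,\qquad R_w(\gamma+su)=\frac1s\int_\kk e^{x(\gamma)+s\phi_+(x)}dx.
\]
A constant ratio must be $-1$. Comparing the terms of order zero in $s$ then gives $\int_\kk(\phi_+-\phi_-)e^{x(\gamma)}dx=0$ for all such $\gamma$. So $\phi_+=\phi_-$.

(2) A concave function that is constant near a point is maximal there. So the chord length is maximal at every vertex of $\pi\p$, and hence constant. Then $y_-$ is both convex and concave.

For the last statement, note that the fibre over a vertex of $\pi\p$ is a face, so it is the edge joining one of the pairs.
\end{proof}

\begin{lemma}\label{lem_const}
Suppose $G\in\C[V]$ divides $I(\p)$ in $K[V]$, and that $\pb=\New(G)$ has an edge parallel to $u$. Then $\p$ is a prism with axis $u$.
\end{lemma}
\begin{proof}
The polytope $\pb$ is a Minkowski summand of $\p$. Call an edge $[v,w]=\p^\omega$ \emph{marked} if $\pb^\omega$ is not a point. Some edge parallel to $u$ is marked. For a marked edge, $\tp_\omega G$ vanishes at some character $\chi$ and divides $R_vX^v+R_wX^w$. Thus $R_v\chi(v)+R_w\chi(w)=0$, and the edge is flat.

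Let $\f=\p^\omega$ be a two-dimensional face containing a marked edge. In $\f$, the two neighbours of a flat edge are parallel, so the exterior angles at its ends add up to $\pi$. Hence $\f$ is not a triangle, and it is a quadrilateral as soon as it has two disjoint marked edges. If $\pb^\omega$ is a segment, then $\f$ has two parallel marked edges, so it is a parallelogram. If $\pb^\omega$ is a polygon, then $\f$ has at least three marked edges. It is then a quadrilateral with two adjacent flat edges, so again a parallelogram, and all its edges are marked. In both cases the edge opposite a marked edge is marked.

Therefore, if the fibre over a vertex of $\pi\p$ is a marked edge, so is the fibre over each adjacent vertex. The graph of $\pi\p$ is connected, and Lemma \ref{lem_flat} applies.
\end{proof}

\section{Algebraic irreducibility}\label{sec_alg}

\subsection{Normalized factorizations}
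Call a factorization $I(\p)=FG$ in $K[V]$ \emph{normalized} if $F$ and $G$ are entire functions and their coefficients are homogeneous, of degrees $-k_F$ and $-k_G$. Then $k_F+k_G=n$. Since $F(0)G(0)=\vol(\p)\ne0$, both $k_F$ and $k_G$ are non-negative. We choose one vector in each edge direction of $\p$.

\begin{lemma}\label{lem_norm}
Every factorization becomes normalized after moving an element of $K^*$ from one factor to the other. In a normalized factorization the edge directions split into two disjoint sets $E_F$ and $E_G$ with the following property. The coefficients of $F$ have at most simple poles, and only along $e^\perp$ for $e\in E_F$, and likewise for $G$.
\end{lemma}
\begin{proof}
Let $\Delta$ be the product of the linear forms of the edge directions. By Gauss's lemma we may rescale so that $\Delta I(\p)=F'G'$ with polynomial coefficients. These coefficients are homogeneous, because factors of a homogeneous element of a graded domain are homogeneous. Each linear factor of $\Delta$ divides one of the entire functions $F'$, $G'$. Dividing it out gives the first claim.

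For an irreducible homogeneous polynomial $D$, let $\ord_DF$ be the least order of a coefficient of $F$ along $D$. This is additive on products. It is at most $0$, for otherwise $F$ would vanish on the cone $\{D=0\}$, and so at the origin. The same holds for $G$. Finally, $\ord_DI(\p)$ is $-1$ for edge directions and non-negative otherwise.
\end{proof}

We speak of \emph{$F$-edges} and \emph{$G$-edges}, and write $V_F$ and $V_G$ for the spans of $E_F$ and $E_G$. If $E_F=\emptyset$, then the coefficients of $F$ are polynomials, so $k_F=0$ and $F\in\C[V]$.

\subsection{Restriction to faces}
Let $W$ be the direction space of a proper face of positive dimension. Write
\[
\ini_WF=\sum_{c\in W^\perp}F^{[c]}(\beta,\gamma)X^c,
\]
where each $F^{[c]}$ is supported in $W$. Its coefficients are homogeneous of degree $-\rho_W(F)$ in $\beta$ and of degree $\rho_W(F)-k_F$ in $\gamma$. Their denominators divide $\prod_{e\in E_F\cap W}e(\beta)$ times a product of forms $e(\gamma)$ with $e\in E_F\setminus W$.

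For $e\in E_F\cap W$, the column sums in (E) have no factor $e$ in their denominators, and this survives expansion in $\varepsilon$. So, for generic $\gamma$, each $F^{[c]}$ is an entire function of $\beta$. We may therefore put
\[
\overline F=\sum_cF^{[c]}(0,\gamma)X^c .
\]
The coefficients of $\overline F$ are rational in $\gamma$ and homogeneous of degree $\rho_W(F)-k_F$. They are polynomials if $E_F\subset W$.

\begin{lemma}\label{lem_face}
\begin{enumerate}
\item If $\lin(\f)=W$, then $I(\f)$ has a normalized factorization with degrees $\rho_W(F)$ and $\rho_W(G)$, which splits the edges of $\f$ in the same way as $FG$ does.
\item We have $\overline F\,\overline G=\sum_{\lin(\f)=W}\vol(\f)\,R(\tc_\f^\p)\,X^{\pi\f}$.
\item If $\rho_W(G)=0$, then $\overline G$ is the restriction of the function $G$ to $W_\C^\perp$.
\end{enumerate}
\end{lemma}
\begin{proof}
Lemma \ref{lem_degen} computes $\ini_WF\cdot\ini_WG$. For (1), apply $\tp_\omega$, where $\f=\p^\omega$. This gives $F^{[c]}G^{[c']}=R(\tc^\p_\f)(\gamma)I(\f)$ for a single pair $c,c'$, after translating $\f$ into $W$. Now fix a generic $\gamma$. For (2), set $\beta=0$. For (3), let $\varepsilon\to0$ in $G(\varepsilon\beta+\gamma)$ and in $G^{[c]}(\varepsilon\beta,\gamma)$. In both cases the coefficient of $e^{c(\gamma)}$ tends to the sum of the coefficients of $G^{[c]}$.
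\end{proof}

\subsection{The splitting of the edges}
\begin{proposition}\label{prop_split}
In every normalized factorization, $V=V_F\oplus V_G$, with $\dim V_F=k_F$ and $\dim V_G=k_G$.
\end{proposition}
\begin{proof}
We use induction on $n$. For $n=1$ one of $E_F$, $E_G$ is empty, and the claim is clear. Let $n\ge2$. By Lemma \ref{lem_face}(1) and induction, we know the following.
\begin{itemize}
\item[$(*)$] In a proper face with direction space $W\neq0$, the $F$-edges and the $G$-edges span complementary subspaces of $W$, of dimensions $\rho_W(F)$ and $\rho_W(G)$.
\end{itemize}

\emph{Step 1: if $V_F\ne0$, there is a proper face made of $F$-edges whose direction space is $V_F$ when $V_F\ne V$, and a hyperplane when $V_F=V$.}

For $n=2$ take any $F$-edge. Let $n\geq 3$. By $(*)$, the $F$-edges of a two-dimensional face are none of its edges, all of them, or two opposite sides of a parallelogram. So they add up to zero around the face. Fix a base vertex, and let $v_F$ be the sum of the $F$-edge vectors along a path from it to $v$. This does not depend on the path. Let $\p_F$ be the convex hull of the points $v_F$.

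Every vertex is joined to $\p^\omega$ by a path along which $\omega$ strictly increases. It follows that $\p_F^\omega$ is the convex hull of the $v_F$ with $v\in\p^\omega$. Hence $\lin(\p_F^\omega)$ is spanned by the $F$-edges of $\p^\omega$. Now take $\omega$ generic in $V_F^\perp$ if $V_F\ne V$, and normal to a facet of $\p_F$ otherwise. In both cases the $F$-edges of $\p^\omega$ span $\lin(\p^\omega)$. By $(*)$ this face has no $G$-edges.

Let $W$ be the direction space of this face. Then $\rho_W(F)=\dim W$ and $\rho_W(G)=0$. So $\overline G$ is entire and $\overline G(0)\ne0$.

\emph{Step 2: if $V_F\ne V$, then $k_F=\dim V_F$.}

We may assume $V_F\neq0$, and we take $W=V_F$. The coefficients of $\overline F$ are homogeneous polynomials of degree $\dim V_F-k_F$. So the sum in Lemma \ref{lem_face}(2) is entire. This sum is Brion's formula for $\pi\p$, with each vertex weighted by the $(\dim W)$-dimensional volume of its fibre. By (E), the weights at adjacent vertices agree. Hence $\overline F\,\overline G$ is a positive multiple of $I(\pi\p)$, and $\overline F(0)\ne0$. This forces the degree to be zero.

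\emph{Step 3: if $V_F=V$, then $k_G\le1$.}

Here $W$ is a hyperplane, and $W^\perp$ has a single coordinate $t$. We have $\overline G=t^{-k_G}g(t)$ for an exponential sum $g$, which vanishes at $0$ to order exactly $k_G$. By Lemma \ref{lem_face}(2), $g$ divides
\[
\vol(\f)e^{th}-\vol(\f')e^{th'}
\]
in $\C[\R]$. Here $\f$ is our facet, $\f'$ is the opposite face, $h\neq h'$, and volumes are $(n-1)$-dimensional. This expression vanishes at $0$ to order at most one. So $k_G\le1$, with equality only if $\vol(\f')=\vol(\f)$.

\emph{Step 4: conclusion.}

The previous steps also hold with $F$ and $G$ exchanged. If $V_F$ and $V_G$ are both proper subspaces, Step 2 finishes the proof, since $V_F+V_G=V$. So assume $V_F=V$. If $V_G=0$ we are done.

If $0\ne V_G\ne V$, then Steps 2 and 3 give $E_G=\{e\}$ and $k_G=1$. Thus $e\cdot G\in\C[V]$. By (E), its coefficients add up to zero in each column in the direction $e$. So its Newton polytope has an edge parallel to $e$. By Lemma \ref{lem_const}, $\p$ is a prism with axis $e$. Its other edges then lie in a hyperplane, which contradicts $V_F=V$.

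If $V_G=V$, then Step 3 gives $n=2$ and $k_F=k_G=1$. Lemma \ref{lem_plane} below excludes this case.
\end{proof}

\subsection{The remaining planar case}\label{sec_plane}
\begin{lemma}\label{lem_plane}
There is no normalized factorization with $n=2$, $k_F=k_G=1$, and $|E_F|,|E_G|\ge2$.
\end{lemma}
\begin{proof}
By the equality case of Step 3, each edge has an opposite edge of the same length. So $\p$ is centrally symmetric, with at least eight edges. From now on $e\in E_F$ and $d\in E_G$ denote actual edge vectors. Let $\nu_e$ be a unit normal to $e$, and let $u_e$ be the translation that carries one edge with vector $e$ to the opposite one.

For an edge $[v,w]$, the ratio $R_v/R_w$ is a quotient of two independent linear forms. By Eisenstein's criterion, $R_vX^v+R_wX^w$ is irreducible in $K[V]$. So each edge of $\p$ comes entirely from $\pa=\New(F)$ or entirely from $\pb=\New(G)$.

Partial fractions give
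\[
F=\sum_{e}\frac{F_e}{e(\alpha)},\qquad G=\sum_d\frac{G_d}{d(\alpha)},\qquad F_e,G_d\in\C[V].
\]
By Lemma \ref{lem_degen} with $W=\R e$, we have, up to a unit,
\begin{equation}\label{residue}
F_eS_e=(1-X^e)(1-X^{u_e}),\qquad\text{where } S_e:=\sum_d\frac{G_d}{d(\nu_e)},
\end{equation}
and the product is supported on the ends of the two edges parallel to $e$. So in the directions $\pm\nu_e$, the support of $F_e$ reaches the boundary of $\pa$, and that of $S_e$ reaches the boundary of $\pb$. By (E), each column of $F_e$ in the direction $e$ has coefficient sum zero. Hence the two edges parallel to $e$ come from $\pa$. Similarly, those parallel to $d$ come from $\pb$.

After translations, $\pa$ and $\pb$ are polygons symmetric about the origin, with edge vectors $\pm E_F$ and $\pm E_G$. Let $\pm b_e$ be the vertices of $\pb$ exposed by $\pm\nu_e$. The polytope $\New(S_e)$ is a summand of a parallelogram and has no edge parallel to $e$. So it is the segment $[-b_e,b_e]$. It follows from \eqref{residue} that
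\[
F_e=(1-X^e)T_e,
\]
where $T_e$ is supported on a line parallel to $b_e$, and $S_eT_e$ is a binomial. Also $\New(F_e)$ is the convex hull of the two edges of $\pa$ parallel to $e$. The symmetric statements hold for $G_d=(1-X^d)T_d$.

At a vertex $b$ of $\pb$, the coefficient of $G$ is therefore $c/d(\alpha)+c'/d'(\alpha)$. Here $d,d'$ are the two edges at $b$, and $cc'\neq0$. This coefficient vanishes on only one line through the origin. Its value at $\nu_e$ is the coefficient of $S_e$ at $b$, which is zero whenever $b\ne\pm b_e$. So each of the $|E_G|$ pairs $\pm b$ differs from $\pm b_e$ for at most one $e$. Thus
\[
|E_F|\,(|E_G|-1)\le|E_G|.
\]
This forces $|E_F|=|E_G|=2$, so $\pa$ and $\pb$ are parallelograms.

The two sums $S_e$ are independent linear combinations of the two $G_d$. So each $G_d$ is supported on the diagonals of $\pb$. Being $(1-X^d)T_d$, it is also supported on two opposite sides of $\pb$. Hence it is supported on the vertices, and $T_d$ and $S_e$ are binomials. By symmetry $T_e$ is a binomial.

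A product of two binomials supported on parallel lines is a binomial only if the two have the same length. So the side $\New(T_e)$ of $\pa$ is a translate of the diagonal $[-b_e,b_e]$ of $\pb$, for both $e$. This gives $\vol(\pa)=2\vol(\pb)$. By symmetry $\vol(\pb)=2\vol(\pa)$, a contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{thm_alg}}
\begin{proof}
Let $I(\p)=FG$ be a normalized factorization. By Proposition \ref{prop_split}, each vertex cone of $\p$ is the product of a cone in $V_F$ and a cone in $V_G$. Since $\p$ is the intersection of its vertex cones, it is the product of a polytope in $V_F$ and one in $V_G$. As $\p$ is indecomposable, we may assume $V_G=0$. Then $G\in\C[V]$, and $G$ is a monomial by Lemma \ref{lem_const}. So $I(\p)$ is irreducible in $K[V]$.

Suppose that it is reducible in $\overline K[\Gamma]$, for some finitely generated $\Gamma$. Up to a unit it is then a product of $r>1$ distinct Galois conjugates $g_1,\dots,g_r$. These have a common Newton polytope, a translate of $\p/r$.

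Choose an edge $[v,w]=\p^\omega$, and write $w-v=Ne_0$ with $e_0$ primitive in $\Gamma$. Up to a unit, $\tp_\omega I(\p)$ is the separable polynomial $X^{Ne_0}+R_v/R_w$ in $X^{e_0}$. The $\tp_\omega g_i$ partition its roots into non-empty sets. Hence every $g_i$ is defined over the splitting field of this polynomial, which is a cyclic extension of $K$. Grouping the $g_i$, we obtain a prime $p$, an extension $K'=K(\eta)$ of degree $p$ with $\eta^p\in K$, and $g\in K'[\Gamma]$, such that $I(\p)$ is a unit times the product of the $p$ conjugates of $g$.

Since $\eta^p$ is not a $p$-th power in $K$, there is an irreducible polynomial $D$ with $p\nmid\ord_D(\eta^p)$. The valuation $\ord_D$ is totally ramified in $K'$, so the Galois group acts trivially on the residue field. Divide $g$ by a coefficient of least valuation. Then all conjugates of $g$ have the same reduction. So the part of $I(\p)$ of least order along $D$ is a unit times a $p$-th power.

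By \eqref{sumzero}, that part has at least two terms. It is supported on vertices of $\p$, no three of which are collinear. So along an edge of its Newton polytope it is a binomial. A binomial is not a unit times a $p$-th power, and we have a contradiction.
\end{proof}

\section{Irreducibility: discrete setting}\label{sec_disc}

\subsection{Two algebraic lemmas}
We use Ax's theorem \cite{ax} in the following form. Let $y_1,\dots,y_N$ be holomorphic functions on a connected complex manifold, linearly independent over $\Q$ modulo constants. Then the field $\C(y_1,\dots,y_N,e^{y_1},\dots,e^{y_N})$ has transcendence degree over $\C$ at least $N$ plus the generic rank of $(dy_1,\dots,dy_N)$.

\begin{lemma}\label{lem_ax}
Let $f\in\C[V]$ be irreducible, and let $Y$ be a component of its zero set that is not a hyperplane. Then $f$ divides every exponential sum that vanishes on $Y$, and $f$ vanishes to order one along $Y$.
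\end{lemma}
\begin{proof}
Let $a_1,\dots,a_N$ be a basis of a group $\Gamma$ containing the frequencies of both sums, and let $m$ be the dimension of its real span. No non-zero element of $\Gamma$ is constant on $Y$. On $Y$, the $a_j$ have rank at least $m-1$ and generate a field of transcendence degree at most $m$. By Ax's theorem, the $e^{a_j}$ generate a field of transcendence degree at least $N-1$. So the image of $Y$ in $(\C^*)^N$ is Zariski dense in the irreducible hypersurface defined by $f$. This proves the first claim.

For the second, arrange that $0$ is a vertex of $\New(f)$. A generic first derivative of $f$ is then non-zero and has a strictly smaller Newton polytope. So it is not divisible by $f$.
\end{proof}

The point of the next lemma is that $H$ does not depend on $q_0$. It uses the Abhyankar--Jung theorem (see \cite{PR}): if the discriminant of a monic polynomial of degree $d$ over $\C\{w_1,\dots,w_r\}$ is a monomial times a unit, then its roots are convergent power series in the $w_i^{1/d!}$.

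\begin{lemma}\label{lem_puiseux}
Let $p(q)\neq0$ be an exponential sum, and let
\[
g(s,q)=p(q)+\sum_jc_je^{y_jq-h_js}
\]
be a finite sum with $y_j\in\R$ and $h_j>0$. There is a finitely generated monoid $H\subset[0,\infty)$ with the following property. If $q_0$ is a zero of $p$ of multiplicity $d$, then for $\re s$ large, depending on $q_0$, the $d$ zeros of $g(s,\cdot)$ near $q_0$ are given by absolutely convergent series $q_0+\sum_{h\in H\setminus\{0\}}b_he^{-hs}$.
\end{lemma}
\begin{proof}
Only finitely many $d$ occur, so fix one. Put $q=q_0+\delta$ and $z_j=e^{-h_js}$. Then $g$ is a power series in $\delta$ and $z$. Its coefficients are polynomials in the finitely many numbers $\theta_y=e^{yq_0}$, where $y$ runs over the frequencies in $q$.

Treat the $\theta_y$ as indeterminates. Let $B$ be the Noetherian ring obtained from $\C[\theta]$ by setting the coefficients of $1,\delta,\dots,\delta^{d-1}$ equal to zero and inverting that of $\delta^d$. Formal Weierstrass preparation gives a monic polynomial $P\in B[[z]][\delta]$ of degree $d$. For each $q_0$ it specializes to the analytic Weierstrass polynomial of $g$.

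For $1\le k\le d$, let $\Delta_k\in B[[z]]$ be the $k\times k$ Hankel determinant of the power sums of the roots of $P$. Substitute $z_j=e^{-h_js}$, so that the exponents lie in the monoid $H_0$ generated by the $h_j$. Finitely many coefficients of $\Delta_k$ generate the ideal of all its coefficients. So the leading exponent $\lambda$ of a non-zero specialization of $\Delta_k$ lies in a finite set, independent of $q_0$. For each such $\lambda$, Dickson's lemma shows that $H_0\cap[\lambda,\infty)$ is a finite union of sets $h+H_0$.

Choose positive numbers $\lambda_1,\dots,\lambda_r$, independent over $\Q$, whose monoid contains the $h_j$ and these finitely many differences $h-\lambda$. To do so, enclose the given numbers in a rational simplicial cone inside the positive half of their $\Q$-span, and scale its generators down. In the variables $w_i=e^{-\lambda_is}$, each specialization of $\Delta_k$ is zero or a monomial times a unit.

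The last non-zero $\Delta_k$ is a positive integer times the discriminant of the squarefree part of the specialized $P$. So the Abhyankar--Jung theorem applies, and we may take $H$ to be generated by the $\lambda_i/d!$.
\end{proof}

\subsection{Two variables}\label{sec_two}
\begin{proposition}\label{prop_two}
Theorem \ref{thm_sums} holds for $n=2$.
\end{proposition}
\begin{proof}
Write $\alpha=(s,t)$, and write $z=(x,y)$ for points of $V$. Choose the coordinates so that the frequencies of $f$ have distinct $y$-coordinates. Scale the outer normal $\nu_e$ of each side $e$ of $\New(f)$ so that its first coordinate is $\pm1$. Call $e$ a \emph{right} or a \emph{left} side accordingly.

At a zero of $f$ no term can dominate the sum of the others. So $\re\alpha$ is within bounded distance of one of the rays $\R_+\nu_e$. In particular
\begin{equation}\label{strip}
|\re t|\le C(1+|\re s|)\qquad\text{on }\{f=0\}.
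\end{equation}
By Section \ref{sec_onevar}, the number of zeros of $f(s,\cdot)$ in a horizontal strip of height one is bounded uniformly in $s$.

Let $Y$ be a component of $\{f=0\}$ that is not a line. We will construct an exponential sum that vanishes on every other component, but not on $Y$. By Lemma \ref{lem_ax}, this shows that $Y$ is the only such component.

\emph{Step 1: a distribution attached to $Y$.}
For $\psi\in C_c^\infty(V)$ let $\widetilde\psi(\alpha)=\int\psi(z)e^{z(\alpha)}dz$. Define
\[
\mathcal T(\psi)=\frac1{2\pi i}\int_{\re s=\sigma}\ \sum_{\tau:\,(s,\tau)\in Y}\widetilde\psi(s,\tau)\,ds .
\]
Here and below, points are counted with their intersection multiplicity. The sum is an entire function of $s$ that decreases rapidly in vertical strips. So $\mathcal T$ is a distribution, and it does not depend on $\sigma$.

\emph{Step 2: the support of $\mathcal T$.}
Let $e$ be a right side, with $\nu_e=(1,\kappa)$. Put $q=t-\kappa s$ and $x'=z(\nu_e)$, so that $z(\alpha)=x's+yq$. After division by an exponential in $s$, the sum $f$ has the form in Lemma \ref{lem_puiseux}, with $p$ the part of $f$ on $e$. For $\re s$ large, each zero of $f$ has $\re q$ bounded for exactly one right side. Splitting the sum over $\tau$ accordingly, we get $\mathcal T=\sum_{e\text{ right}}\mathcal T_e$.

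Fix $e$, and surround each zero of $p$ by a disc of small fixed radius. The connected components of the union of these discs have bounded diameter; call them \emph{clusters}. By the lower bound on $|p|$, there is $\sigma_0$ such that, for $\re s\ge\sigma_0$, all zeros belonging to $e$ lie in the interiors of clusters. Thus $\mathcal T_e$ is a convergent sum of distributions, one for each cluster.

For a single cluster we may move the line of integration as far to the right as we like. By Lemma \ref{lem_puiseux}, the points of $Y$ in the cluster are then given by finitely many series $q(s)$. For each of them, $e^{yq(s)}=\sum_{h\in H}w_h(y)e^{-hs}$ with smooth $w_h$. Fourier inversion in $s$ shows that this series contributes
\[
\sum_{h\in H}\int\psi(x'=h,\,y)\,w_h(y)\,dy .
\]
So $z(\nu_e)\cdot\mathcal T_e$ is supported on the union $L_e$ of the lines $z(\nu_e)=h$ with $h\in H\setminus\{0\}$. This family of lines is locally finite.

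Letting $\sigma\to-\infty$ instead, we get $\mathcal T=\sum_{e\text{ left}}\mathcal T_e$, with the same description. Put $Q(z)=\prod_ez(\nu_e)$, the product being over all sides. Then $Q\mathcal T$ is supported in
\[
\Big(\bigcup_{e\text{ right}}L_e\Big)\cap\Big(\bigcup_{e\text{ left}}L_e\Big).
\]
No line occurs in both unions, since parallel sides have opposite normals and $h>0$. Hence \emph{$Q\mathcal T$ has locally finite support}.

\emph{Step 3: an exponential sum that detects $Y$.}
Let
\[
\Phi(s,t)=\sum_{\tau:\,(s,\tau)\in Y}(t-\tau)^{-2}.
\]
Locally, $\Phi$ is $-\partial_t^2\log g$ plus a holomorphic function, where $g$ is an equation of $Y$. So $f^2\Phi$ is entire. Around any $t$ there is a circle of radius between $1$ and $2$ whose distance from the zeros of $f(s,\cdot)$ is bounded below. The maximum principle then gives $|f^2\Phi|\le Ce^{C|\re\alpha|}$.

Let $N$ be the number of sides plus two, and put
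\[
A=f^N\Big(\prod_e\partial_{\nu_e}\Big)\Phi .
\]
This is a polynomial in the derivatives of $f$ and of $f^2\Phi$. So $A$ is entire and satisfies a bound of the same form. It vanishes on every component of $\{f=0\}$ other than $Y$. At a generic point of $Y$ it equals a non-zero constant times $(f/g)^N(\partial_tg)^2\prod_e\partial_{\nu_e}g$. This is non-zero, because $Y$ is not a line and $f$ vanishes to order one along $Y$.

It remains to see that $A$ is an exponential sum. By \eqref{strip}, $\Phi$ is bounded and holomorphic in the tube $\re t>C(1+|\re s|)+1$. There it is a Laplace transform $\mathcal S(e^{-z(\alpha)})$, where $\mathcal S$ is a distribution supported in the cone $|x|\le Cy$ \cite[Section 7.4]{hormander}. Explicitly, for large $c$,
\[
\mathcal S(\psi)=(2\pi i)^{-2}\iint_{\re\alpha=(0,c)}\Phi\,\widetilde\psi\,ds\,dt .
\]
If $\psi$ is supported in $y>0$, we may close the $t$-contour to the left. Taking residues gives $\mathcal S=y\mathcal T$ on $y>0$. So $Q\mathcal S$ has locally finite support.

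Now $A$ is the Laplace transform of a finite linear combination of translates of $Q\mathcal S$. By the Paley--Wiener--Schwartz theorem, this combination has compact support, and hence finite support. Since $A$ is bounded on $iV$, no derivatives of Dirac masses occur. So $A$ is an exponential sum.

\emph{Step 4: existence of $Y$.}
Suppose that all components are lines, and take a right side $e$. The $d$ series at a zero $q_0$ of $p$ must then be constant. So every column of $f$ in the direction $e$ vanishes at $q_0$ to order at least $d$. By Ritt's quotient theorem \cite{ritt29}, $p$ divides every column, and hence divides $f$. This is impossible, since $f$ is irreducible and $\New(f)$ is a polygon.
\end{proof}

\subsection{Proof of Theorem \ref{thm_sums}}
\begin{proof}
The statement on multiplicity is in Lemma \ref{lem_ax}. Choose a plane $L\subset V$ such that the projection onto $L$ is injective on the $\Q$-span of the frequencies, and keeps non-parallel differences of frequencies non-parallel. Almost every plane will do. The restriction of $f$ to any slice $\alpha_0+L_\C$ is irreducible and has a two-dimensional Newton polygon. By Proposition \ref{prop_two}, its zero set has exactly one component that is not a line. So $\{f=0\}$ is not a union of hyperplanes.

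Suppose that a slice contains a line on which $f$ vanishes. By (H) and the choice of $L$, there is a difference $u$ of frequencies that is constant on this line, and all columns of $f$ in the direction $u$ vanish on it. So the line lies in a hyperplane on which $f$ vanishes.

Let $Y_1\ne Y_2$ be components that are not hyperplanes. Choose $\xi\in L$ on which the frequencies take distinct values. The sum of $\tau^{-2}$ over all $\tau$ with $\alpha_0+\tau\xi\in Y_i$ is a meromorphic function of $\alpha_0$ with a pole along $Y_i$. It is therefore non-zero almost everywhere. So almost every slice meets both $Y_1$ and $Y_2$, necessarily in curves.

The set $Y_1\cap Y_2$ has codimension two, and so does the intersection of each $Y_i$ with each of the countably many hyperplanes in $\{f=0\}$. Almost every slice meets these sets only in isolated points. Such a slice contains two distinct components that are not lines, a contradiction.
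\end{proof}

\section{Irreducibility: continuous setting}\label{sec_cont}

In this section $\p$ is indecomposable and $n\ge2$. In particular, $\p$ is not a prism.

\subsection{The limiting exponential sums}
For $\omega\in V$ and a unitary character $\chi$ of the abstract group $V$, put
\[
f_{\omega,\chi}(\alpha)=\sum_vR_v(\omega)\chi(v)e^{v(\alpha)} .
\]
Let $\chi_T(v)=e^{iTv(\omega)}$. If all $R_v(\omega)$ are finite, homogeneity gives
\begin{equation}\label{limit}
(iT)^nI(\p;iT\omega+\alpha)-f_{\omega,\chi_T}(\alpha)\longrightarrow0\qquad(T\to+\infty),
\end{equation}
locally uniformly in $\alpha$.

\begin{lemma}\label{lem_limit}
For almost every $\omega\in V$, and for every $\chi$, the divisor of $f_{\omega,\chi}$ is reduced and irreducible.
\end{lemma}
\begin{proof}
The $R_v$ are defined over the countable field $k_0$ generated by the coordinates of the vertices. For almost every $\omega$, the coordinates of $\omega$ are algebraically independent over $k_0$, so $k_0(\omega)\simeq k_0(\alpha)$. Absolute irreducibility of a Laurent polynomial does not depend on the algebraically closed field containing its coefficients. By Theorem \ref{thm_alg}, $f_{\omega,\chi}$ is irreducible in $\C[V]$. By Theorem \ref{thm_sums}, it only remains to exclude hyperplanes.

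Suppose $f_{\omega,\chi}$ vanishes on $\{u(\alpha)=c\}$. By (H), the vertices fall into pairs $\{v,v+l_vu\}$ with $l_v>0$, and
\begin{equation}\label{pairs}
R_v(\omega)+R_{v+l_vu}(\omega)\,\chi(l_vu)\,e^{cl_v}=0
\end{equation}
for each pair. Only finitely many directions $u$ can occur; fix one.

If all $l_v$ are integer multiples of some $l$, then \eqref{pairs} shows that $e^{lu(\alpha)}-e^{cl}$ divides $f_{\omega,\chi}$ in $\C[V]$. This contradicts irreducibility.

Otherwise, put $r_v=R_v/R_{v+l_vu}$. By \eqref{pairs}, the numbers $l_v^{-1}\log|r_v(\omega)|$ are all equal. If this holds on a set of positive measure, then the rational forms $l_v^{-1}dr_v/r_v$ coincide. So for each irreducible polynomial $D$, the number $l_v^{-1}\ord_Dr_v$ does not depend on $v$. As the $l_v$ are not all commensurable, this number is zero. Hence all $r_v$ are constant, and $\p$ is a prism by Lemma \ref{lem_flat}, a contradiction.
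\end{proof}

Let $\Omega$ be the set of $\omega$ for which Lemma \ref{lem_limit} holds, the $R_v(\omega)$ are finite and non-zero, and the $v(\omega)$ are distinct. It has full measure and is stable under multiplication by $\R^*$.

\subsection{Every component meets most lines infinitely often}
\begin{lemma}\label{lem_infinite}
No component $Y$ of the zero set of $I(\p;\cdot)$ is algebraic. Moreover, $Y\cap\C\omega$ is infinite for almost every $\omega\in V$.
\end{lemma}
\begin{proof}
Note that $0\notin Y$. Suppose $Y$ is algebraic. The zeros and poles of $R_v$ form cones, so $R_v$ restricts to a non-zero rational function on $Y$. By Lemma \ref{lem_indep}, $Y$ is a hyperplane $\{u(\alpha)=c\}$ with $c\ne0$, and each column of $I(\p)$ in the direction $u$ vanishes on it. So the vertices fall into pairs $\{v,w\}$ with $R_v/R_w$ constant on $Y$. By homogeneity these ratios are constant. This contradicts Lemma \ref{lem_flat}.

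For $\omega\in V_\C$ and $k\ge2$, put $\sigma_k(\omega)=\sum_{t\omega\in Y}t^{-k}$, counting multiplicities. By Jensen's formula the number of $t$ with $|t|\le r$ is $O(r)$, locally uniformly in $\omega$. So $\sigma_k$ is entire. Being homogeneous, it is a polynomial.

The function $\sum_k\sigma_{k+2}(\omega)z^k$ has one simple pole for each point of $Y\cap\C\omega$. By Kronecker's theorem, the number of these points is the rank of the Hankel matrix $(\sigma_{i+j+2}(\omega))_{i,j\ge0}$. Suppose this rank is finite on a subset of $V$ that is not null. Then all minors of some fixed size vanish identically, so the rank is bounded on $V_\C$. Let $N$ be its maximum.

Let $P(\omega)$ be the determinant whose rows are $(\sigma_{i+j+2}(\omega))_{0\le j\le N}$, for $0\le i<N$, together with $(1,\dots,1)$. The first $N$ rows lie in the span of the vectors $(t^{-j})_j$ with $t\omega\in Y$. If $\omega\in Y$, so does the last row, and $P(\omega)=0$. If there are exactly $N$ such $t$ and none equals $1$, then $P(\omega)\neq0$ by Vandermonde's formula. Thus $Y$ is a component of the algebraic hypersurface $\{P=0\}$, which we have excluded.
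\end{proof}

\subsection{Proof of Theorem \ref{thm_main}}
\begin{proof}
Every effective divisor on $V_\C$ is the divisor of an entire function. So it suffices to show that, if $I(\p;\cdot)=FG$ with $F$ and $G$ entire, then exactly one factor has zeros.

\emph{Step 1: one direction.}
Fix $\omega\in\Omega$ and a compact set $\mathcal K\subset V_\C$. We claim that, for large $T$, at most one of $F$, $G$ has a zero in $iT\omega+\mathcal K$.

Suppose that both do along a sequence $T_j\to\infty$. Passing to a subsequence, we may assume that $\chi_{T_j}$ converges on the vertices to a character $\chi$. By \eqref{limit}, the divisors of $I(\p;iT_j\omega+\cdot)$ converge to that of $f_{\omega,\chi}$. So the translated divisors of $F$ and $G$ have locally bounded volume. By Bishop's compactness theorem \cite[Sections 15--16]{chirka}, along a subsequence they converge to effective divisors. Both limits meet $\mathcal K$, and their sum is the divisor of $f_{\omega,\chi}$. This contradicts Lemma \ref{lem_limit}.

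By compactness in $\chi$, Hurwitz's theorem and \eqref{limit}, there is a closed ball $\mathcal K_0$ such that $I(\p;\cdot)$ has a zero in $iT\omega+\mathcal K_0$ for all large $T$. Apply the claim to sets $\mathcal K$ containing $\mathcal K_0+i[-1,1]\omega$. It shows that the factor which vanishes in $iT\omega+\mathcal K$ is the same for all large $T$, and does not depend on $\mathcal K$. Call this factor the \emph{owner} of $\omega$.

\emph{Step 2: all directions have the same owner.}
Let $[v,w]$ be an edge, let $e=w-v$, and let $N\subset V$ be the relative interior of the normal cone of the edge. Take $\omega_0,\omega_1\in\Omega$ on which $e$ is positive, and scale them so that $e(\omega_0)=e(\omega_1)=1$. The set
\[
U=\{\omega-i\nu:\ \omega\in V,\ e(\omega)=1,\ \nu\in N\}
\]
is open and convex in the complex hyperplane $\{e=1\}$, and it has $\omega_0$ and $\omega_1$ on its boundary. So there is a path $\omega(\tau)$ from $\omega_0$ to $\omega_1$, with interior in $U$, on which all the coefficients of \eqref{brion} are finite and non-zero. Let $\lambda(\tau)$ be a continuous logarithm of $-R_v(\omega(\tau))/R_w(\omega(\tau))$.

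Fix $\nu_0\in N$. For $T\in2\pi\Z$ positive and $\sigma>0$, consider the points
\[
\alpha=iT\omega(\tau)+\sigma\nu_0+z\,e/|e|^2,\qquad|z-\lambda(\tau)|\le1 .
\]
There $e(\alpha)=iT+z$. For every vertex $v'$ other than $v$ and $w$ we have $|e^{(v'-v)(\alpha)}|\le Ce^{-c\sigma}$, with $c>0$. Hence
\[
\frac{I(\p;\alpha)}{R_v(\alpha)e^{v(\alpha)}}=1-e^{z-\lambda(\tau)}+O(e^{-c\sigma})+o(1)\qquad(T\to\infty),
\]
uniformly in $\tau$ and $z$.

Fix a large $\sigma$, and then let $T$ be large. By Rouch\'e's theorem there is exactly one zero $z(\tau)$ in the disc. It is simple, and it depends continuously on $\tau$. At a simple zero exactly one of $F$, $G$ vanishes, so the same factor vanishes along the whole path. The ends of the path are at bounded distance from $iT\omega_0$ and $iT\omega_1$. So $\omega_0$ and $\omega_1$ have the same owner.

Thus the owner is constant on $\Omega\cap\{e>0\}$. Exchanging $v$ and $w$, it is also constant on $\Omega\cap\{e<0\}$. Using two non-parallel edges, we see that it is constant on $\Omega$. Say that it is $F$; in particular $F$ has zeros.

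\emph{Step 3: the other factor has no zeros.}
Let $\omega\in\Omega$. The function $t^nI(\p;t\omega)$ is an exponential sum in $t$, so its zeros have bounded real part. By Step 1, applied to $\omega$ and $-\omega$, only finitely many of them are zeros of $G(t\omega)$. By Lemma \ref{lem_infinite}, $G$ has no zeros at all.
\end{proof}

\section{Convolution and phase retrieval}

For a compactly supported distribution $\mu$, let $\widetilde\mu(\alpha)=\mu(e^{x(\alpha)})$. This is an entire function of exponential type. If two non-zero functions of exponential type have the same divisor, then their quotient is $ce^{x(\alpha)}$ with $x\in V_\C$. This follows by applying Hadamard's theorem on each line through a point where they do not vanish.

Let $\q\subset V$ be an indecomposable polytope of dimension at least two. The transform of $\mu_\q$ is pulled back from $\lin(\q)_\C$, up to an exponential factor. By Theorem \ref{thm_main} and Lemma \ref{lem_infinite}, its divisor $Z(\q)$ is reduced, irreducible, and not a hyperplane.

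\begin{proof}[Proof of Corollary \ref{cor_ufd}]
(1) The transform of one factor has no zeros, so it equals $ce^{x(\alpha)}$. It grows at most polynomially on $iV$, so $x$ is real.

(2) The components of the divisor of the convolution that are not hyperplanes are the $Z(\p_i)$ with $\dim\p_i\ge2$, with their multiplicities. If $Z(\q)=Z(\q')$, then $\widetilde\mu_\q=ce^{x(\alpha)}\widetilde\mu_{\q'}$. Both transforms are positive on $V$, so $x$ is real and $\q=\q'+x$.

A segment with vector $e$ contributes the hyperplanes $e(\alpha)=2\pi im$ with $m\neq0$. In each direction, a hyperplane nearest to the origin identifies the longest segment. Remove its contribution and repeat.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor_phase}]
Reflecting a summand conjugates its Fourier transform, so the listed distributions have the right modulus.

Conversely, suppose $|\widetilde\mu|=|I(\p;\cdot)|$ on $iV$. For an entire function $F$, put $F^*(\alpha)=\overline{F(-\overline\alpha)}$. Then
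\[
\widetilde\mu\,\widetilde\mu^*=I(\p;\cdot)\,I(\p;\cdot)^*
\]
on $iV$, and hence everywhere. The involution $\alpha\mapsto-\overline\alpha$ fixes each hyperplane coming from a segment, and it exchanges $Z(\p_i)$ with $Z(-\p_i)$.

Each component coming from $\pm\p_i$ is invariant under translation by $\lin(\p_i)^\perp_\C$. For $i\neq j$, this space and $\lin(\p_j)^\perp_\C$ together span $V_\C$. So different summands share no component.

A component fixed by the involution has multiplicity two on the right, and so has multiplicity one in $\widetilde\mu$. If $Z(\p_i)\ne Z(-\p_i)$, then exactly one of the two occurs in $\widetilde\mu$, with multiplicity one. Hence $\widetilde\mu$ has the same divisor as $I(\q;\cdot)$ for some $\q=\pm\p_1\oplus\dots\oplus\pm\p_r$. Thus $\widetilde\mu=ce^{x(\alpha)}I(\q;\alpha)$. Comparing moduli on $iV$ shows that $x$ is real and $|c|=1$.
\end{proof}

\end{document}
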